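\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\def\C{{\mathbb C}} \def\R{{\mathbb R}} \def\Q{{\mathbb Q}}
\def\PP{{\mathbb P}} \def\cP{{\mathcal P}} \def\fm{{\mathfrak m}}
\def\e{\varepsilon} \def\w{\omega} \def\d{{\mathrm d}} \def\ii{{\mathrm i}}
\DeclareMathOperator{\mult}{mult} \DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res} \DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Eu}{Eu} \DeclareMathOperator{\dv}{div}

\begin{document}

\title{Multiplicity cycles for arbitrary foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the intersections between a leaf of a polynomial foliation and a
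degenerating family of complete intersections that converge to a point $p$,
and bound this count, for all $p$ at once, by the multiplicity at $p$ of one
algebraic cycle. Binyamini constructed such cycles for Pfaffian foliations
and conjectured that they exist in general. We prove the conjecture, including
its form for non-isolated intersections. We also remove the factor
$2^{i(i-1)/2}$ from the degree estimates: for a foliation of codimension $k$,
the constant for the part of the cycle of dimension $k-i$ is $(4k+3)^i$. This
improves the Pfaffian case as well. The base $4k+3$ cannot be replaced by a
number independent of $k$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $M=\C^n$ carry a polynomial foliation with leaves of dimension $m$ and
codimension $k=n-m$. Let $f_1,\ldots,f_m$ be polynomials of degrees
$\beta_1,\ldots,\beta_m$ whose coefficients depend on a small parameter $e$.
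Denote by $\mu(p)$ the number of their isolated common zeros on the leaf
through $p$ that tend to $p$ as $e\to0$. If $p$ is an isolated zero of the
limiting system on the leaf, then $\mu(p)$ is its multiplicity. Applications to
\L ojasiewicz inequalities and to local topology require the general case,
where the limiting zero need not be isolated.

Binyamini \cite{B} proposed to control the whole function $\mu$ by a
\emph{multiplicity cycle}: an effective algebraic cycle $\Gamma$ of mixed
dimension with $\mu(p)\le\mult_p\Gamma$ for all $p$. For a Pfaffian chain of
one-forms of degrees $\alpha_1,\ldots,\alpha_k$ he constructed such a cycle,
whose $j$-dimensional part $\Gamma^{n-j}$ satisfies
\begin{equation}\label{eq:old}
 \deg\Gamma^{n-j}\le\frac{k!}{j!}\,2^{(k-j)(k-j-1)/2}
 \beta_1\cdots\beta_m S^{k-j},\qquad S=\sum\alpha_i+\sum\beta_i
\end{equation}
\cite[Theorems 1 and 2]{B}. The proof iterates Gabrielov's complex Rolle
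lemma \cite{G1}. This requires the triangular structure of a Pfaffian chain,
and it doubles the degrees at each step, which accounts for the power of $2$.
The same factor occurs in Gabrielov's estimate at one point, and in
Khovanskii's real estimate, where it is believed to be unnecessary
\cite{BH}. In \cite[\S4.2.1]{B} it is conjectured that multiplicity cycles
with $\deg\Gamma^{n-j}=O(d^{n-j})$, where $d=\max\beta_i$, exist for every
foliation. A proof for isolated intersections is announced there, and the
case of deformations is left open.

For general foliations with $m=1$, see the estimates of Nesterenko \cite{N},
Gabrielov \cite{G2} and Binyamini \cite{B2,B3,B}. For arbitrary $m$,
Gabrielov and Khovanskii \cite{GK} bounded the multiplicity of an isolated
zero by $O(d^{2n})$. Binyamini and Novikov \cite{BN} treated deformations that
are Noetherian in $e$, with a bound whose exponent in $d$ is $n^{O(m)}$.
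Khovanskii's effectivity conjecture was later settled in \cite{B4}. These last
three works do not produce multiplicity cycles.

\subsection{Statement of the main result}

Let $k,m\ge1$. Let $\Omega$ be a polynomial $k$-form on $M$, with coefficients
of degree at most $\alpha$, which is decomposable at every point. Where
$\Omega\ne0$ its kernel is a field of $m$-planes. A point $p$ is
\emph{integrable} if $\Omega(p)\ne0$ and some germ $L_p$ of an $m$-dimensional
manifold through $p$ is tangent to this field. We assume nothing about the
points near $p$, and no triangularity. The setting of \cite{B} is the case
$\Omega=\w_1\wedge\cdots\wedge\w_k$ of a Pfaffian chain.

Let $f=(f_1,\ldots,f_m)$, where $f_i\in\C\{e\}[x_1,\ldots,x_n]$ has degree at
most $\beta_i\ge1$ in $x$. Put
\[
 S:=\alpha+\beta_1+\cdots+\beta_m.
\]

\begin{Def}
For an integrable point $p$, the \emph{deformation multiplicity}
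$\mult_p(f;\Omega)$ is the number of isolated zeros of $f(\cdot,\e)$ on $L_p$,
counted with multiplicity, that converge to $p$ as $\e\to0$, $\e\neq0$.
\end{Def}

\begin{Thm}\label{thm:main}
There is an effective algebraic cycle $\Gamma$ in $M$, with components of
dimension at most $k$, such that
\[
 \mult_p(f;\Omega)\le\mult_p\Gamma
\]
at every integrable point $p$, and
\begin{equation}\label{eq:new}
 \deg\Gamma^{n-j}\le(4k+3)^{k-j}\,\beta_1\cdots\beta_m\,S^{k-j},
 \qquad j=0,\ldots,k.
\end{equation}
\end{Thm}

This proves both forms of the conjecture (Corollary~\ref{cor:conj}). Since
$k!/j!\ge((k+1)/\exp(1))^{k-j}$, it also replaces the factor
$2^{(k-j)(k-j-1)/2}$ in \eqref{eq:old} by at most $11^{k-j}$. The bound
\eqref{eq:new} is smaller than \eqref{eq:old} whenever $k-j\ge8$; for
$1\le k-j\le7$ the Pfaffian constant in \eqref{eq:old} can be the smaller one.

The powers of $S$ in \eqref{eq:new} are optimal, and some growth of the base
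with $k$ is necessary.

\begin{Prop}\label{prop:lower}
\begin{enumerate}
\item For all $\alpha,\beta_i\ge1$ and $0\le j\le k$ there are $f,\Omega$ with
$\mult_p(f;\Omega)\ge\beta_1\cdots\beta_m\alpha^{k-j}$ along a $j$-plane. The
components of dimension at least $j$ in any multiplicity cycle then have at
least this total degree.
\item If Theorem~\ref{thm:main} holds for a given $k$ with a number $C>0$ in
place of $4k+3$, then $C\ge\log(k+1)$.
\end{enumerate}
\end{Prop}

We do not determine the best base between $\log(k+1)$ and $4k+3$.

The proof does not use induction on the forms. We regard $\{f=0\}$ as a
variety foliated by curves, on which $e$ is the time. We replace $e$ by a
function $G$ that also vanishes where the Jacobian, or some component of the
velocity $e\,\d x/\d e$, vanishes. The fibers of $G$ avoid the singularities of
the flow, so their tangencies with it are described by successive derivatives
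of one function, and the degrees of these grow only linearly. A
Poincar\'e--Hopf argument bounds the multiplicity by the Euler characteristics
of the tangency loci.

A sum of Euler characteristics of this type was introduced by Gabrielov
\cite{G2} for $m=1$, and extended to isolated intersections in \cite{GK}. Its
estimation by polar varieties follows \cite{B2}. Differentiation in $e$ is the
device by which \cite{G1} handles non-isolated limits, and generic residues
play a role similar to the one in \cite{Si}. The new points are the choice of
$G$ and the boundary analysis of Lemma~\ref{lem:adm}, which requires no
properness.

\subsection{Structure of this paper}

In \S\ref{sec:back} we collect the tools from intersection theory and topology.
In \S\ref{sec:top} we prove the topological estimate, and in \S\ref{sec:mc} we
construct the cycles. Applications and lower bounds are in \S\ref{sec:app}.
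A compactness argument is deferred to \S\ref{sec:comp}.

\section{Background}\label{sec:back}

\subsection{Cycles and degrees}

All cycles are effective. For an irreducible variety $W$ and a polynomial $h$,
let $W*h$ be $W$ if $h$ vanishes on $W$, and $W\cdot\dv h$ otherwise. Extend
this by linearity. Then \cite[\S4.3]{B}
\begin{equation}\label{eq:nodrop}
 h(q)=0\quad\Longrightarrow\quad\mult_q(W*h)\ge\mult_qW .
\end{equation}

For a cycle $W$ of pure dimension $a$ in $\C^n_x\times\C^n_z$, let $\deg_jW$ be
its intersection number with $j$ generic affine hyperplanes in $x$ and $a-j$
generic affine hyperplanes in $z$. It is zero if $j>a$. This is a bidegree of
the closure in $\PP^n\times\PP^n$, so it does not increase under
specialization.

\begin{Lem}\label{lem:restrict}
For $W$ as above there is a cycle $\Gamma$ in $\C^n_x$ with
$\deg\Gamma^{n-j}\le\deg_jW$ for all $j$, and
$\mult_{(p,0)}W\le\mult_p\Gamma$ for all $p$.
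\end{Lem}
\begin{proof}
Take $\Gamma=(\cdots(W*z_1)\cdots)*z_n$, which is supported on $\{z=0\}$. Apply
\eqref{eq:nodrop}, and note that a proper intersection with $\dv z_i$ does not
increase $\deg_j$.
\end{proof}

Denote by $h_t$ the complete homogeneous symmetric polynomial of degree $t$.

\begin{Lem}\label{lem:bezout}
Let $\psi_1,\ldots,\psi_r\colon\C^n\to\C^{n+1}$ be polynomial maps of degrees at
most $d_1,\ldots,d_r$, and let $t=n+2-r$ lie between $0$ and $n$. Let
$F_1,\ldots,F_{n-t}$ be polynomials. The system $F=0$, $\sum v_i\psi_i=0$ has at
most $h_t(d_1,\ldots,d_r)\prod\deg F_i$ isolated solutions in
$\C^n\times\PP^{r-1}$.
\end{Lem}
\begin{proof}
Work on the bundle of lines in $\bigoplus\mathcal O(-d_i)$ over $\PP^n$. The
second condition consists of $n+1=r-1+t$ sections of the tautological bundle
$\mathcal O(1)$. The corresponding power of its Chern class pushes forward to
$h_t(d_1,\ldots,d_r)$ times the class of a linear space of codimension $t$.
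All line bundles involved are globally generated, so the intersection number
bounds the number of isolated solutions \cite[\S12.2]{F}.
\end{proof}

\subsection{Euler numbers}

Let $Y$ be a compact domain with smooth boundary in a complex manifold of
dimension $s$, and $A$ a complex vector bundle of rank $s$ on $Y$. For a
continuous section $v$ with no zeros on $\partial Y$, let $\eu(A,v)$ be its
algebraic number of zeros. It depends only on the homotopy class of the
non-vanishing section $v|_{\partial Y}$. For $s=0$ it is $\#Y$. We write $T^*Y$
for the holomorphic cotangent bundle. If $\rho$ is a defining function for the
boundary, the Poincar\'e--Hopf theorem gives
\begin{equation}\label{eq:ph}
 \eu(T^*Y,\partial\rho)=(-1)^s\chi(Y).
\end{equation}

\begin{Lem}\label{lem:modif}
Let $\phi\colon A\to A'$ be a holomorphic map of bundles of rank $s$. Suppose
that the divisor $D$ of $\det\phi$ is smooth, reduced and transverse to
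$\partial Y$. If $v$ is a section of $A$ and $\phi v$ has no zeros on
$\partial Y$, then
\[
 \eu(A',\phi v)=\eu(A,v)+\eu\bigl(\phi(A|_D),\phi v|_D\bigr).
\]
\end{Lem}
\begin{proof}
Perturb $v$ so that it has no zeros on $D$, and so that $v$ and $\phi v|_D$ are
transverse to the zero sections of $A$ and $\phi(A|_D)$. Off $D$, the sections
$v$ and $\phi v$ have the same zeros and indices. Near a point of $D=\{w=0\}$
there are frames in which $\phi(v_1,v')=(wv_1,v')$. At a zero of $\phi v$ on
$D$ we have $v_1\ne0$, so its index is the index of $v'|_D$.
\end{proof}

\subsection{Milnor fibers and polar cycles}\label{sec:polar}

Let $Z$ be an analytic subset of an affine space $\mathbb A$, of pure dimension
$s+1$. Let $G$ be a holomorphic function such that $Z\setminus\{G=0\}$ is smooth
and dense in $Z$, and let $G(o)=0$. The \emph{Milnor fiber} $Y$ is the part of
$Z\cap\{G=\e\}$ in a closed ball about $o$, where the ball is small and
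$\e\ne0$ is much smaller.

Let $\Lambda\subset\mathbb A\times\PP(\mathbb A^*)$ be the closure of the set of
pairs $(q,[\lambda])$ such that $q\in Z$, $G(q)\ne0$, $\d G|_{T_qZ}\ne0$, and
$\lambda$ vanishes on $T_qZ\cap\ker\d G$. For $0\le a\le s$, take a generic
linear subspace $\Pi_a\subset\PP(\mathbb A^*)$ of dimension $a$. The
\emph{polar cycle} $\cP_a$ is the direct image in $\mathbb A$ of
$\Lambda\cap(\mathbb A\times\Pi_a)$. By Bertini's theorem this intersection is
reduced of dimension $a+1$, and the pairs described above are dense in it. We
will use the formula
\begin{equation}\label{eq:polar}
 \chi(Y)=\sum_{a=0}^s(-1)^{s-a}\mult_o(\cP_a\cdot\dv G).
\end{equation}

It combines two standard theorems. First, near $o$ one has
$\Lambda\cdot\dv G=\sum m_W\Lambda_W$, where the $\Lambda_W$ are projectivized
conormal varieties, and
\[
 \chi(Y)=\sum(-1)^{s-\dim W}m_W\Eu_W(o),
\]
where $\Eu$ is the local Euler obstruction (Sabbah \cite{Sa}). Second,
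\[
 \Eu_W(o)=\sum_a(-1)^{\dim W-a}\mult_oP_a(W),
\]
where the generic polar variety $P_a(W)$, of dimension $a$, is the direct image
of $\Lambda_W\cap(\mathbb A\times\Pi_a)$ (L\^e and Teissier \cite{LT}). For
generic $\Pi_a$ all intersections are proper, and the projection formula gives
$\sum m_WP_a(W)=\cP_a\cdot\dv G$. This yields \eqref{eq:polar}.

\section{A topological estimate for the multiplicity}\label{sec:top}

Throughout this section we fix a finite set $P$ of integrable points, and write
$\mu(p)=\mult_p(f;\Omega)$.

\subsection{A smoothing deformation}

Define a vector field $\xi$ on the $(x,e)$-space, and a function $J$, by
\[
 (\xi\phi)\,\d x_1\wedge\cdots\wedge\d x_n\wedge\d e
 =\d f_1\wedge\cdots\wedge\d f_m\wedge\Omega\wedge\d\phi,\qquad J=\xi e.
\]
The field $\xi$ annihilates the $f_i$ and lies in the kernel of $\Omega$. Its
coefficients, including $J$, have degree at most $S$ in $x$. A zero of
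$f(\cdot,\e)$ on $L_p$ is simple exactly when $J\neq0$ there.

\begin{Lem}\label{lem:smooth}
After replacing $f$ by polynomials in $(x,e)$ with the same bounds on the
degrees in $x$, and keeping the original numbers $\mu(p)$, we may assume the
following. For each $p\in P$ the set $\{f=0\}\cap(L_p\times\C)$ contains distinct
branches of curves at $(p,0)$, of total degree at least $\mu(p)$ over the
$e$-axis, on each of which $eJ\not\equiv0$ and $x$ is not constant.
\end{Lem}
\begin{proof}
This is the perturbation used in \cite{G1,B}. The zeros counted by $\mu(p)$ are
given by finitely many Puiseux series in $e$. By the \L ojasiewicz inequality
there are $b_1,b_2>0$ such that, for small $e\ne0$, the balls of radius
$|e|^{b_1}$ about them in $L_p$ are disjoint, contain no other zeros, and have
$|f|\ge|e|^{b_2}$ on their boundaries.

Take an integer $b>b_2$ for all $p\in P$. Truncate $f$ modulo $e^b$ and subtract
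$e^bv$, where $v\in\C^m$ is generic. By Rouch\'e's theorem the new system has
$\mu(p)$ zeros in these balls. By the theorems of Sard and Fubini they are
simple for almost all $e$. Finally, $x$ is not constant on a branch because
the new $f(p,e)$ is not identically zero.
\end{proof}

From now on $f$ is as in Lemma~\ref{lem:smooth}.

\subsection{The tangency varieties}

Put $\eta=e\xi/J$, so that $\eta e=e$. Let
$\widehat X\subset\C^n_x\times\C_e\times\C^n_z$ be the Zariski closure of the
smooth $(k+1)$-dimensional variety
\[
 \{f=0,\ eJ\ne0,\ z_i=\eta x_i\text{ for }i=1,\ldots,n\}.
\]
On the branches of Lemma~\ref{lem:smooth} we have $z=e\,\d x/\d e$. This is not
identically zero, and it tends to $0$ because $x-p$ is a Puiseux series with
positive exponents. The branches at $(p,0)$ therefore lift to branches of
$\widehat X$ through the point $(p,0,0)$.

Choose generic linear forms $H_1,\ldots,H_k$ on $\C^n$ and put
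\[
 G_0=e,\qquad G_\nu=H_\nu(z)\ \ (1\le\nu\le k),\qquad G_{k+1}=J,\qquad
 g=G_0\cdots G_{k+1}.
\]
Then $g$ does not vanish identically on any of the lifted branches. Since
$\widehat X\cap\{e=0\}$ has dimension at most $k$,
\begin{equation}\label{eq:finite}
 \widehat X\cap\{G_0=\cdots=G_k=0\}\setminus\{z=0\}\quad\text{is finite.}
\end{equation}
Let $X_0=\widehat X\setminus\{g=0\}$. We identify it with a smooth open subset of
$\{f=0\}$, on which $\eta$ is a vector field without zeros.

The construction depends on parameters $c=(c_1,\ldots,c_{k+1})\in\R_{>0}^{k+1}$
and $Q=q_1e+\cdots+q_{k+1}e^{k+1}$, where $q_\nu\in\C$. Set $c_0=1$ and define
\begin{gather*}
 \theta=\sum_{\nu=0}^{k+1}c_\nu\frac{\d G_\nu}{G_\nu}+\d Q,\qquad
 u_1=\theta(\eta),\qquad u_{l+1}=\eta u_l,\\
 X_l=X_0\cap\{u_1=\cdots=u_l=0\}.
\end{gather*}
None of these objects singles out a point of $P$.

\subsection{Behavior at the boundary}

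Fix $p\in P$. Put $o=(p,0,0)$ and $\rho=|x-p|^2+|e|^2+|z|^2$. Let
$y=(y_1,\ldots,y_k)$ be holomorphic functions with independent differentials
defining $L_p$. Near $p$ the annihilator of $\ker\Omega$ is a bundle of rank
$k$, and along $L_p$ it is the conormal bundle. It therefore has a holomorphic
frame with
\begin{equation}\label{eq:frame}
 \w_i=\d y_i+\sum_{i'}y_{i'}\sigma_{ii'},
\end{equation}
where the $\sigma_{ii'}$ are holomorphic one-forms. As $J\ne0$ on $X_0$, the
forms $\w_1,\ldots,\w_k,\d e$ are a coframe on $X_0$ near $o$. In particular
$X_0\cap\{y=0\}$ is a smooth curve. Its closure is analytic, and near $o$ it
meets $\{g=0\}$ at most in $o$.

Away from this curve consider the smooth $(1,0)$-forms
\[
 \gamma=\frac1{|y|^2}\sum_{i=1}^k\bar y_i\w_i,\qquad
 \gamma'=\frac1\rho\sum_{i=1}^n\overline{(x_i-p_i)}
 \Bigl(\d x_i-z_i\frac{\d e}e\Bigr).
\]
Both annihilate $\eta$.

\begin{Def}
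The pair $(c,Q)$ is \emph{admissible at $p$} if it has the following
properties.
\begin{itemize}
\item[(A)] Zero is a regular value of $(u_1,\ldots,u_l)$ on $X_0$ for
$l=1,\ldots,k+1$.
\item[(B)] There is $\sigma>0$ such that for every small $r>0$ there is
$\delta>0$ for which the following holds. If $0\le l\le k$ and $q\in X_l$
satisfies $\rho(q)=r$ and $|g(q)|<\delta$, then $y(q)\ne0$, and as forms on
$T_qX_l$:
\begin{itemize}
\item[(B1)] $\gamma+\ii\tau\gamma'\ne0$ for $0\le\tau\le\sigma$;
\item[(B2)] $\theta$ and $\partial\log\rho$ are linearly independent, and
\[
 \gamma+\ii\sigma\gamma'\notin\C\,\theta-\ii\R_{\ge0}\,\partial\log\rho.
\]
\end{itemize}
\end{itemize}
\end{Def}

\begin{Lem}\label{lem:adm}
The pairs admissible at $p$ contain a dense open subset of
$\R_{>0}^{k+1}\times\C^{k+1}$.
\end{Lem}
\begin{proof}
Admissibility is a first-order condition on restricted analytic functions. The
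admissible set is thus definable in the o-minimal structure $\R_{\rm an}$
\cite{DD}, and it suffices to show that its complement has measure zero.

The contribution of $Q$ to $u_l$ is $\sum_\nu\nu^lq_\nu e^\nu$. Since $e\ne0$ on
$X_0$, the Vandermonde determinant shows that $(u_1,\ldots,u_{k+1})$ is a
submersion as a function of $Q$. By Sard's theorem, for each $c$, property (A)
holds for almost all $Q$. We assume (A), assume that $c_0,\ldots,c_{k+1}$ are
\emph{linearly independent over $\Q$}, and prove (B).

The condition $y(q)\ne0$ holds for small $\delta$ by the remark on the curve
$X_0\cap\{y=0\}$. For $l=k$ the variety $\overline{X_l}$ is a curve, and for
small $r$ and $\delta$ there are no points $q$ to consider. So let $l<k$. Then
$y$ does not vanish identically on any component of $\overline{X_l}$ at $o$.

\emph{Step 1: logarithmic forms.} Over a small neighborhood of $o$, take a
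resolution $\pi\colon\widetilde X\to\overline{X_l}$ which is an isomorphism over
$X_l\setminus\{y=0\}$, and on which the ideals $(y)$, $(G_\nu)$ and the maximal
ideal $\fm$ of $o$ become locally principal, with zeros on a simple normal
crossings divisor $D$. Clearly $\theta$ is a section of the logarithmic
cotangent bundle $T^*\widetilde X(\log D)$.

Locally $y=w\hat y$, where $w$ is a monomial and $\hat y$ has no zeros. By
\eqref{eq:frame}, $\gamma-\d w/w$ is a smooth form. So $\gamma$ is a smooth
section of the same bundle, and its residue along a component $E$ of $D$ is
$\ord_E(y)$.

Similarly $(x-p,e,z)=w\cdot(\hat x,\hat e,\hat z)$ for another monomial $w$, with
$h=|\hat x|^2+|\hat e|^2+|\hat z|^2>0$. Then
\begin{align*}
 \gamma'&=\frac1h\sum_i\overline{\hat x_i}
 \Bigl(\d\hat x_i+\hat x_i\frac{\d w}w-\hat z_i\frac{\d e}e\Bigr),\\
 \partial\log\rho&=\frac1h\sum_{v\in\{\hat x_i,\hat e,\hat z_i\}}
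 \bar v\Bigl(\d v+v\frac{\d w}w\Bigr).
\end{align*}
These are smooth sections as well, and \emph{they agree at every point where
$\hat e=\hat z=0$}. The residue of $\partial\log\rho$ along $E$ is $\ord_E\fm$.

\emph{Step 2: the corners.} Let $E$ be a component of $D$ mapped to $o$, let
$E'$ be a component of $\{g=0\}$ not mapped to $o$, and let $q\in E\cap E'$. Then
\[
 \ord_E\fm>0,\qquad\ord_{E'}\fm=0,\qquad\ord_E(y)>0,\qquad
 \res_{E'}\theta=\sum c_\nu\ord_{E'}G_\nu>0.
\]
On the fiber of the logarithmic cotangent bundle at $q$ define the functional
\[
 \lambda(\psi)=\frac1{\ord_E\fm}
 \Bigl(\res_E\psi-\frac{\res_E\theta}{\res_{E'}\theta}\,\res_{E'}\psi\Bigr).
\]
We have $\lambda(\theta)=0$ and $\lambda(\partial\log\rho)=1$, while
$\theta(q)\neq0$. Thus these two forms are independent at $q$. The number
$\lambda(\gamma)$ is real and depends only on $E$ and $E'$.

We claim that $\lambda(\gamma)=0$ implies $\lambda(\gamma')=1$. Indeed, the
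equation $\lambda(\gamma)=0$ reads
\[
 \ord_E(y)\sum c_\nu\ord_{E'}G_\nu=\ord_{E'}(y)\sum c_\nu\ord_EG_\nu .
\]
The left side is positive, so $\ord_{E'}(y)>0$. By the independence of the
$c_\nu$,
\[
 \ord_E(y)\ord_{E'}G_\nu=\ord_{E'}(y)\ord_EG_\nu\qquad\text{for every }\nu.
\]
The functions $G_0,\ldots,G_k$ vanish at $o$, hence on $E$, and therefore also
on $E'$. By \eqref{eq:finite}, $e$ and $z$ vanish on $E'$. Since
$\ord_{E'}\fm=0$, so do $\hat e$ and $\hat z$. By Step 1,
$\gamma'(q)=(\partial\log\rho)(q)$, which proves the claim.

The union $K$ of all the corners $E\cap E'$ is compact. So for small
$\sigma>0$, at each point of $K$ the number $\lambda(\gamma+\ii\sigma\gamma')$
either has non-zero real part or equals $\ii\sigma$. In both cases it is not in
$-\ii\R_{\ge0}$. Also $\res_E(\gamma+\ii\tau\gamma')\ne0$ for
$0\le\tau\le\sigma$, if $\sigma$ is small. Thus (B1) and (B2) hold on $K$, in the
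logarithmic cotangent bundle.

\emph{Step 3: conclusion.} Conditions (B1) and (B2) are open, so they hold on
a neighborhood $U$ of $K$. The compact sets $\{\rho=r,\ g=0\}\subset\widetilde X$
lie in the union of the $E'$, and as $r\to0$ they accumulate only on $K$. For
small $r$ they lie in $U$, and then so does $\{\rho=r,\ |g|<\delta\}$ for small
$\delta$. Off $D$ the logarithmic cotangent bundle is $T^*X_l$, and (B) follows.
\end{proof}

\subsection{The Euler characteristics}

Suppose now that $c$ is rational, with common denominator $N$, and put
\[
 G=\exp(NQ)\prod_{\nu=0}^{k+1}G_\nu^{Nc_\nu},\qquad\text{so that }\d G=NG\theta.
\]

\begin{Prop}\label{prop:euler}
Let $(c,Q)$ be admissible at $p$, with $c$ rational, and let $Y_l$ be the Milnor
fiber of $G$ on $\overline{X_l}$ at $o$. Then
\[
 N\mu(p)\le\sum_{l=0}^k\chi(Y_l).
\]
\end{Prop}
\begin{proof}
Write $Y_l=X_l\cap\{G=\e,\ \rho\le r\}$ with $0<|\e|\ll r\ll1$. Here $\e$ is a
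regular value of $G$ on each $X_l$ near $o$, and (B) applies on $\partial Y_l$.
Thus $Y_l$ is a compact manifold with boundary, of complex dimension $k-l$,
with $TY_l=TX_l\cap\ker\theta$. By (A) and (B2), $Y_{l+1}$ is a smooth reduced
divisor in $Y_l$, defined by $u_{l+1}$ and transverse to the boundary. The set
$X_{k+1}$ is finite and does not contain $o$, so $Y_{k+1}=\emptyset$.

The form $v=|y|^2(\gamma+\ii\sigma\gamma')$ is smooth on $X_0$ near $o$ and
annihilates $\eta$. By (B2), the segment from $v$ to $\ii\,\partial\rho$ avoids
zero in $T^*Y_l$ over $\partial Y_l$. So \eqref{eq:ph} gives
\begin{equation}\label{eq:chi}
 \eu(T^*Y_l,v)=(-1)^{k-l}\chi(Y_l).
\end{equation}

Let $A_0$ be the annihilator of $\eta$ in $T^*X_0|_{Y_0}$. For $l\ge1$ the field
$\eta$ is tangent to $Y_{l-1}$ at the points of $Y_l$, because
$\theta(\eta)=u_1$ and $\d u_i(\eta)=u_{i+1}$. Let $A_l$ be the annihilator of
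$\eta$ in $T^*Y_{l-1}|_{Y_l}$. Each $A_l$ is a bundle of rank $k-l$ on $Y_l$, and
$v$ defines a section of it.

Consider the restriction map $\phi_l\colon A_l\to T^*Y_l$. The hyperplane $TY_l$
is the kernel of $\theta$ in $TX_0$ if $l=0$, and the kernel of $\d u_l$ in
$TY_{l-1}$ if $l\ge1$. Up to a unit, $\det\phi_l$ is the value of this form on
$\eta$, namely $u_{l+1}$. Over $Y_{l+1}$ the image of $\phi_l$ is $A_{l+1}$. Put
$n_l=\eu(A_l,v)$ and $n_{k+1}=0$. Lemma~\ref{lem:modif} and \eqref{eq:chi} give
\[
 (-1)^{k-l}\chi(Y_l)=n_l+n_{l+1},\qquad\text{hence}\qquad
 \sum_{l=0}^k\chi(Y_l)=(-1)^kn_0 .
\]

By (B1), we may compute $n_0$ with the section $|y|^2\gamma=\sum\bar y_i\w_i$.
The $\w_i$ are a frame of $A_0$. So $(-1)^kn_0$ is the number of zeros of the
holomorphic map $y$ on $Y_0$, counted with their positive multiplicities. On
each lifted branch of Lemma~\ref{lem:smooth} we have $y=0$ and
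$\ord G\ge N\ord e$. These branches therefore contain at least $N\mu(p)$ points
of $Y_0$.
\end{proof}

\section{The multiplicity cycles}\label{sec:mc}

We keep the notation of \S\ref{sec:top}. For $a+l\le k$ let $\cP_{l,a}$ be the
polar cycle of \S\ref{sec:polar} for $Z=\overline{X_l}$. It is algebraic, since
$\ker\d G=\ker\theta$ and $\{G=0\}=\{g=0\}$. Put
\[
 W_{l,a}=\cP_{l,a}\cdot\dv e,
\]
a cycle of dimension $a$ in $\C^n_x\times\C^n_z$.

\begin{Lem}\label{lem:deg}
Assume \textup{(A)}, and let $t=k-l-a$ and $j\le a$. Then
\[
 \deg_jW_{l,a}\le\binom{l+t+1}{t}(2k+1)^{l+t}\,\beta_1\cdots\beta_m\,S^{k-j}.
\]
Moreover, the total degree of $\cP_{l,a}$ is bounded independently of $c$, $Q$
and $\Pi_a$.
\end{Lem}
\begin{proof}
We work in the $(x,e)$-space, substituting $z_i=e\,\xi x_i/J$. Degrees refer to
$x$. Put
\[
 R=eJ\prod_{\nu=1}^k\xi(H_\nu(x)),\qquad U_1=R\,\theta(\xi),\qquad
 U_{i+1}=\xi U_i .
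\]
The form $R\theta$ is polynomial, of degree at most $(k+1)S$. Hence the $U_i$
are polynomials, and
\[
 \deg U_i\le(k+1+i)S\le(2k+1)S\qquad(1\le i\le k).
\]
On $X_0$, by induction, $U_i$ is a unit times $u_i$ modulo
$u_1,\ldots,u_{i-1}$. So $f,U_1,\ldots,U_l$ are transverse equations for $X_l$.
Let $\Pi_a$ be spanned by linear forms $\ell_0,\ldots,\ell_a$ in $(x,e,z)$. After
the substitution, $J^2\d\ell_i$ is a polynomial form of degree at most $2S$.

We may bound $\deg_j$ on a generic fiber $e=\e$ of $\cP_{l,a}$ instead of
$W_{l,a}$. There it counts points $(q,[\lambda])$ of $\Lambda$ with
$[\lambda]\in\Pi_a$, $q\in X_l$ and $\theta|_{T_qX_l}\ne0$, where $q$ satisfies
$j$ generic affine equations in $x$ and $a-j$ in $z$. After multiplication by
$J$, the latter have degree at most $S$. Each such point gives a linear relation
among the $m+l+a+2$ forms
\[
 \d f_1,\ldots,\d f_m,\quad J^2\d\ell_0,\ldots,J^2\d\ell_a,\quad R\theta,\quad
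 \d U_1,\ldots,\d U_l
\]
on $\C^{n+1}$. The relation is determined by $[\lambda]$, because the $\d f_i$,
the $\d U_i$ and $\theta$ are independent at $q$. We thus obtain distinct
isolated solutions of a system as in Lemma~\ref{lem:bezout}, with the same
value of $t$. Their number is at most
\[
 \beta_1\cdots\beta_m\,\bigl((2k+1)S\bigr)^l\,S^{a-j}\,h_t(\mathbf d),
\]
where $\mathbf d$ lists the degrees of the forms.

If $t\ge1$ then $a\le k-1$, and the degrees of the first two groups of forms sum
to at most $S+2(a+1)S\le(2k+1)S$. Replacing several arguments of $h_t$ by their
sum does not decrease its value. This leaves $l+2$ arguments, each at most
$(2k+1)S$, so
\[
 h_t(\mathbf d)\le\binom{l+t+1}t\bigl((2k+1)S\bigr)^t.
\]
This also holds for $t=0$. Since $l+(a-j)+t=k-j$, the first assertion follows.

The degrees of all these equations in $e$ are also bounded independently of
$c$, $Q$ and $\Pi_a$. The second assertion follows from Bezout's theorem.
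\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:compact} below, it suffices to find a cycle satisfying
\eqref{eq:new} that majorizes $\mu$ on a given finite set $P$ of integrable
points. Choose the perturbation of $f$ and the forms $H_\nu$ as in
\S\ref{sec:top}. Put
\[
 \cP=\sum\cP_{l,a},\qquad W=\cP\cdot\dv e=\sum W_{l,a},
\]
where the sums run over the pairs with $t=k-l-a$ even. By Lemma~\ref{lem:deg}
there is a number $B>0$, independent of $c$, $Q$ and the $\Pi_a$, which bounds
$\mult_o(\cP\cdot\dv G_\nu)$ for all $\nu$ and all points $o$.

By Lemma~\ref{lem:adm} there is a pair $(c,Q)$, admissible at every point of
$P$, with $c$ rational and $c_1+\cdots+c_{k+1}<1/B$. Choose the $\Pi_a$ generic
for all the points $o=(p,0,0)$, $p\in P$. Apply Proposition~\ref{prop:euler} and
\eqref{eq:polar}, and discard the negative terms. Since
$\dv G=N\sum c_\nu\dv G_\nu$, division by $N$ gives
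\[
 \mu(p)\le\sum_{\nu=0}^{k+1}c_\nu\mult_o(\cP\cdot\dv G_\nu)<\mult_oW+1.
\]
As the multiplicities are integers, $\mu(p)\le\mult_oW$.

Apply Lemma~\ref{lem:restrict} to each $W_{l,a}$ in $W$, and let $\Gamma$ be the
sum of the resulting cycles. Then $\mu(p)\le\mult_p\Gamma$ on $P$, and $\Gamma$
has dimension at most $k$. Only the terms with $w:=l+t=k-a\le k-j$ contribute to
$\Gamma^{n-j}$. By Lemma~\ref{lem:deg},
\begin{align*}
 \frac{\deg\Gamma^{n-j}}{\beta_1\cdots\beta_mS^{k-j}}
 &\le\sum_{w=0}^{k-j}(2k+1)^w\sum_{t\text{ even}}\binom{w+1}t\\
 &=\sum_{w=0}^{k-j}(4k+2)^w\le(4k+3)^{k-j}.\qedhere
\end{align*}
\end{proof}

\section{Applications and lower bounds}\label{sec:app}

\subsection{Foliations defined by vector fields}

The following is the conjecture of \cite[\S4.2.1]{B}, in its stronger form for
deformations, with an explicit constant.

\begin{Cor}\label{cor:conj}
Let $\zeta_1,\ldots,\zeta_m$ be commuting polynomial vector fields of degree at
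most $\delta$, and let $f_1,\ldots,f_m$ be families of polynomials of degree at
most $d$. There is a cycle $\Gamma$ whose multiplicity majorizes the deformation
multiplicity of $f$ on the leaf at every non-singular point of the foliation,
and
\[
 \deg\Gamma^{n-j}\le d^m\bigl((4k+3)\,m\,(d+\delta)\bigr)^{k-j}.
\]
\end{Cor}
\begin{proof}
Let $\Omega$ be the contraction of $\d x_1\wedge\cdots\wedge\d x_n$ with
$\zeta_1,\ldots,\zeta_m$. It has degree at most $m\delta$, and it is integrable
wherever the fields are independent.
\end{proof}

\subsection{Pfaffian and Noetherian functions}

The multiplicity of a cycle is at most its degree. So Theorem~\ref{thm:main}
gives, at every integrable point,
\[
 \mult_p(f;\Omega)\le\beta_1\cdots\beta_m\bigl((4k+3)S+1\bigr)^k.
\]
The graph of a Noetherian chain of $k$ functions $\phi_l$ of $m$ variables, of
degree $\delta$, is an integral manifold of forms
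$\d\phi_l-\sum_ig_{il}\,\d x_i$ with $\deg g_{il}\le\delta$. The bound applies to
it with $\alpha=\min(m,k)\delta$. In particular, the factor $2^{k(k-1)/2}$ in
Gabrielov's estimate for deformations of Pfaffian intersections \cite{G1} can be
replaced by $2^{O(k\log k)}$.

\subsection{Lower bounds}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
(1) Use coordinates $t_1,\ldots,t_m,x_1,\ldots,x_k$, and write $x_0=t_1$ and
$i=k-j$. Take the foliation generated by
\[
 \partial_{t_1}+\sum_{l=1}^ix_{l-1}^\alpha\partial_{x_l},\qquad
 \partial_{t_2},\ \ldots,\ \partial_{t_m}.
\]
Its form $\Omega$ has degree at most $\alpha$. On the leaf through any point of
the plane $\{t=0,\ x_1=\cdots=x_i=0\}$, the function $x_i$ is a non-zero multiple
of a power of $t_1$ with exponent at least $\alpha^i$. Take
$f=(x_i^{\beta_1},t_2^{\beta_2},\ldots,t_m^{\beta_m})$. At a generic point of the
plane, only components containing the plane contribute to the multiplicity of a
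cycle.

(2) Let $m=1$ and $\delta>k$. On $\C^{k+1}$ take
\[
 \zeta=\sum_{i=1}^{k+1}(x_i^\delta+r_i)\partial_{x_i},\qquad
 f=r_0+\sum_{i=1}^{k+1}3^ix_i,
\]
where $r_0$ is a generic constant and the other $r_i$ are generic polynomials of
degree at most $k$. Here $S=\delta+1$. The leading form of $\zeta^lf$ is a
positive multiple of $\sum3^ix_i^{d_l}$, where $d_l=1+l(\delta-1)$.

These forms, for $0\le l\le k$, have no common zero except the origin. Indeed,
group the non-zero coordinates of a common zero by the value of $x_i^{\delta-1}$.
By Vandermonde, $\sum3^ix_i=0$ in each group. This is impossible, since the
$|x_i|$ in a group are equal.

So the system $f=\zeta f=\cdots=\zeta^kf=0$ has $d_0\cdots d_k$ solutions,
counted with multiplicity. The choice of $r_0$ makes them avoid the finitely many
zeros of $\zeta$. They are also simple. To see this, let $\zeta(q)\ne0$, and take
an affine function $\ell$ with $\ell(q)=0\ne(\zeta\ell)(q)$. For $1\le l\le k$,
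varying $r_1$ in the direction $\ell^{l-1}$ changes $(\zeta^lf)(q)$ to first
order and fixes the earlier derivatives, while varying $r_0$ changes $f(q)$.
Sard's theorem now applies.

Let $P$ be the set of solutions. At each of them $f$ has order at least $k+1$ on
the trajectory, and the order is finite because $P$ is finite. For a cycle $Z$ of
dimension $k-i$, the cycle $(\cdots(Z*f)\cdots)*\zeta^kf$ is supported on $P$.
Each of its terms arises from exactly $k-i$ proper intersections. By
\eqref{eq:nodrop} and Bezout's theorem,
\[
 \sum_{p\in P}\mult_pZ\le d_{i+1}\cdots d_k\deg Z.
\]
Sum the inequality $k+1\le\mult_p\Gamma$ over $P$ and divide by
$\#P=d_1\cdots d_k$. We obtain
\[
 k+1\le\sum_{i=0}^k\frac{C^i(\delta+1)^i}{d_1\cdots d_i}.
\]
As $\delta\to\infty$ the right side tends to $\sum_{i\le k}C^i/i!\le\exp(C)$.
\end{proof}

\section{A compactness property for cycles}\label{sec:comp}

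The following is a variant of the argument in \cite[\S5]{B}.

\begin{Lem}\label{lem:compact}
Let $\mu$ be a function on a subset $U\subset M$, and fix numbers
$D_0,\ldots,D_k$. Suppose that for every finite $P\subset U$ there is a cycle
$\Gamma$ of dimension at most $k$, with $\deg\Gamma^{n-j}\le D_j$ for all $j$,
such that $\mu(p)\le\mult_p\Gamma$ on $P$. Then one such cycle satisfies this
inequality on all of $U$.
\end{Lem}
\begin{proof}
The cycles in $\PP^n$ with these degree bounds form a compact space, a finite
union of products of Chow varieties. Multiplicity is upper semicontinuous on it,
so each $p\in U$ defines a closed subset $\{\mult_p\Gamma\ge\mu(p)\}$. Any finite
collection of these subsets has a common point, hence all of them do. Restrict
the resulting cycle to $M$.
\end{proof}

\end{document}
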